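# Conformal removability of quadratic Julia sets beyond the Yoccoz class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kahn proved that a quadratic Julia set is conformally removable if all cycles are repelling and the map is not infinitely renormalizable. We extend removability to a class of infinitely renormalizable maps, including maps with stationary combinatorics. We also show that an irrationally indifferent cycle always makes the Julia set non-removable. This settles the removability problem for all quadratic polynomials that are not infinitely renormalizable.

## 1. Introduction

A compact set $E\subset\mathbb C$ is *removable* if every homeomorphism of $\mathbb C$ that is conformal off $E$ is conformal. Write $f_c(z)=z^2+c$. Let $K_c$, $J_c$, $G_c$ be its filled Julia set, Julia set and Green function, and let $M$ be the Mandelbrot set.

### Known results

Kahn [K] proved that $J_c$ is removable if all cycles are repelling and $f_c$ is not infinitely renormalizable. Removability is also known for:

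- polynomials whose basin of infinity is a John or Hölder domain (Jones [J], Jones–Smirnov [JS]);
- polynomials satisfying a summability condition (Graczyk–Smirnov [GS]);
- backward contracting polynomials that are expanding away from critical points (Rivera-Letelier–Shen [RS]);
- geometrically finite polynomials with connected Julia set (Lyubich–Merenkov–Mukherjee–Ntalampekos [LMMN, Theorem 9.2]).

Sets of positive area are not removable. Quadratic Julia sets of positive area exist among Siegel, Cremer and infinitely renormalizable maps (Buff–Chéritat [BC], Avila–Lyubich [AL]).

Kahn [K, §4.3] suggested that certain infinitely renormalizable Julia sets should be removable. To my knowledge no example was known, and no quadratic Julia set of zero area was known to be non-removable.

### New results

Suppose $c\in M$ and both fixed points of $f_c$ are repelling. Cut $\{G_c<1\}$ along the rays landing at the dividing fixed point $\alpha$. The components of the $k$-th preimage of the resulting open set are the Yoccoz *pieces* of depth $k$. Let $P_k$ be the one containing $0$. It is defined when $f_c^k(0)\ne\alpha$.

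Call $c$ *regular* if $\overline{P_{b+1}}\subset P_b$ for some $b\ge0$. This is an open condition in $M$. It excludes only the closed main cardioid and the satellite copies of $M$ attached to it (see [Mi1]).

A regular $c$ is *renormalizable* if all $P_k$ are defined and $f_c^p(0)\in K'_c:=\bigcap_kP_k$ for some $p\ge1$. We take $p$ minimal. For large $k$, the map $f_c^p:P_{k+p}\to P_k$ is quadratic-like with connected filled Julia set $K'_c$. It is hybrid equivalent to a unique polynomial $f_{\mathcal R(c)}$ [DH]. This is the usual primitive renormalization. Define its *isolation* by
$$\iota(c)=\frac{\min_{0<j<p}|f_c^j(0)|}{\operatorname{diam}K'_c}.$$

**Theorem A.** *For every compact set $\mathcal K$ of regular parameters there is $\Lambda<\infty$ with the following property. If for every $n\ge0$ the parameter $c_n=\mathcal R^n(c)$ lies in $\mathcal K$, is renormalizable, and satisfies $\iota(c_n)\ge\Lambda$, then $J_c$ is removable.*

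The hypothesis is a high-type condition in the spirit of Lyubich [L]. Neither the periods nor the isolations need to grow with $n$.

For a concrete case, let $I_p$, $p\ge3$, be the real renormalization window of period $p$ closest to $-2$. On it,
$$f_c(0)<\alpha<0<-\alpha<f_c^{p-1}(0)<\dots<f_c^2(0).$$
These windows converge to $-2$, and $\mathcal R$ maps each onto $[-2,1/4]$. So every sequence $(p_n)$ is realized by a parameter with $\mathcal R^n(c)\in I_{p_n}$ for all $n$.

**Corollary.** *There is $p_*$ such that $J_c$ is removable whenever $\mathcal R^n(c)\in I_{p_n}$ with $p_n\ge p_*$ for all $n$. In particular, this holds for the stationary combinatorics $p_n\equiv p\ge p_*$.*

*Proof.* The parameter $-2$ is regular, with $b=2$. Let $\mathcal K$ be a small compact neighbourhood of it in $M$. On $I_p$ we have $|f_c^j(0)|>|\alpha|>1/2$ for $0<j<p$. Each fixed $P_k$ moves continuously near $-2$, and at $-2$ these pieces shrink to $0$. Hence $\operatorname{diam}K'_c\to0$ and $\iota(c)\to\infty$ uniformly on $I_p$ as $p\to\infty$. ∎

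**Theorem B.** *If $f_c$ has an irrationally indifferent cycle, then $J_c$ is not removable. Consequently, if $f_c$ is not infinitely renormalizable, then $J_c$ is removable if and only if $f_c$ has no irrationally indifferent cycle.*

No arithmetic or local connectivity assumption is made. For example, the golden mean Siegel Julia set is non-removable, although it is locally connected [P] and has Hausdorff dimension less than $2$ [Mc2].

The proof of Theorem A uses only classical tools. For Theorem B we prove that a curve-family condition called CNED fails. We then apply the recent theorem that removable sets are CNED [N, Theorem 1.5], which rests on [O, Theorem 5.1]. Both are 2026 preprints. Without [O], our argument and [N, Theorem 1.1] still give non-removability for continuous $W^{1,2}$ functions.

## 2. A removability criterion

Let $E\subset\mathbb C$ be compact. Call $Y\subset E$ *John-accessible* if there are $\lambda,t_0>0$ such that every $y\in Y$ is the limit point of a path $\sigma_y$ in $\mathbb C\setminus E$ that starts at distance at least $t_0$ from $E$ and satisfies
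$$|w-y|\le\lambda\operatorname{dist}(w,E)\qquad(w\in\sigma_y).$$

For an open disc $B$, let $s_B$ be its radius and $tB$ the concentric disc of radius $ts_B$. A countable family $\mathcal F$ of discs is *$\varepsilon$-sparse* if for every $B\in\mathcal F$,
$$\sum_{B'\in N(B)}s_{B'}^2\le\varepsilon s_B^2,\qquad N(B)=\{B'\in\mathcal F\setminus\{B\}:\ s_{B'}\le s_B,\ 10B'\cap10B\neq\emptyset\}.$$

**Proposition 1.** *There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose that for every $\eta>0$ there is an $\varepsilon_0$-sparse family $\mathcal F$ of discs, centred on $E$ and of radii at most $\eta$, such that $Y=E\setminus\bigcup_{B\in\mathcal F}B$ is John-accessible. Then $E$ is removable.*

The John constants may depend arbitrarily on $\eta$.

Let $h$ be a homeomorphism of $\mathbb C$ that is conformal off $E$, and let $u$ be $\operatorname{Re}h$ or $\operatorname{Im}h$. Write $|X|$ for the measure of $X\subset\mathbb R$. If $\gamma$ is a rectifiable path from $a$ to $a'$, then $u(\gamma)$ is an interval, so
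$$|u(a)-u(a')|\le|u(\gamma\cap E)|+\int_{\gamma\setminus E}|h'|\,ds.\tag{1}$$

The first lemma adapts an argument of Jones and Smirnov [JS].

**Lemma 2.** *If $Y$ is John-accessible, there is a Borel function $\rho_Y\ge0$ in $L^2(\mathbb C)$ such that $|u(\gamma\cap Y)|=0$ for every rectifiable path $\gamma$ with $\int_\gamma\rho_Y\,ds<\infty$.*

*Proof.* Consider the closed Whitney squares $Q$ of $\mathbb C\setminus E$ within distance $t_0$ of $E$, with side lengths $\ell(Q)$. By Koebe's theorem, $(\operatorname{diam}h(Q))^2\le C\operatorname{area}h(Q)$, so $\sum_Q(\operatorname{diam}h(Q))^2<\infty$.

There is $\lambda_1\ge2$ such that $y\in\lambda_1Q$ whenever $Q$ meets $\sigma_y$. Put
$$\rho_Y=\sum_Q\frac{\operatorname{diam}h(Q)}{\ell(Q)}\mathbf 1_{2\lambda_1Q}.$$
Bojarski's inequality [Bo] states that $\|\sum a_Q\mathbf 1_{tQ}\|_2\le C(t)\|\sum a_Q\mathbf 1_Q\|_2$ for $a_Q\ge0$. Hence $\rho_Y\in L^2$.

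We may assume that $\gamma$ is nonconstant. For small $t>0$ and $y\in\gamma\cap Y$, take the tail of $\sigma_y$ from its last point at distance $t$ from $E$. Let $\mathcal Q_t$ be the set of squares meeting these tails. They have size $O(t)$, and $\gamma$ has length at least $\ell(Q)$ in each $2\lambda_1Q$. Since $\int_\gamma\rho_Y\,ds<\infty$, we get $\sum_{Q\in\mathcal Q_t}\operatorname{diam}h(Q)\to0$ as $t\to0$.

Only finitely many squares meet $\{\operatorname{dist}(\cdot,E)=t\}$, so $\bigcup\mathcal Q_t$ has finitely many components. Its image under $u$ is therefore a finite union of intervals, of total length at most the sum above. The closure of this image contains $u(\gamma\cap Y)$. ∎

Now let $\mathcal F$ and $Y$ be as in Proposition 1, with $\varepsilon_0\le10^{-4}$. Then $s_{B'}\le s_B/100$ for $B'\in N(B)$. The sets $F_B=B\setminus\bigcup_{B'\in N(B)}B'$ are pairwise disjoint, and $F_B$ has at least half the area of $B$.

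Let $\mathcal M$ be the Hardy–Littlewood maximal operator. For $x\in B$ we have $\|\rho\|_{L^2(5B)}\le Cs_B(\mathcal M\rho^2)(x)^{1/2}$. Kolmogorov's inequality states that
$$\int_F(\mathcal M\rho^2)^{1/2}\le C(\operatorname{area}F)^{1/2}\|\rho\|_2.$$
Applying it to unions of the sets $F_B$ gives, for every $\mathcal G\subset\mathcal F$,
$$\sum_{B\in\mathcal G}s_B\|\rho\|_{L^2(5B)}\le C_1\Big(\sum_{B\in\mathcal G}s_B^2\Big)^{1/2}\|\rho\|_2,\tag{2}$$
where $C_1$ is absolute. Fix $\varepsilon_0\le10^{-4}$ with $24C_1\sqrt{\varepsilon_0}\le1$.

Call $B\in\mathcal F$ a *top disc* if $5B$ meets no larger disc of $\mathcal F$. If $5B$ meets a larger disc $B'$, then $s_{B'}\ge100s_B$ and $2B\subset2B'$. The radii are bounded, so the doubles of the top discs cover $\bigcup\mathcal F$.

The next proof builds paths by detouring around sparse obstacles. Compare [EG].

**Lemma 3.** *For every top disc $B$, we have $\operatorname{osc}_{2B}u\le6\|h'\|_{L^2(5B\setminus E)}$.*

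*Proof.* Say that a compact set *encloses* $X$ if $X$ misses the unbounded component of its complement. Fix a Borel function $\rho\ge0$ in $L^2$ and a finite family $\mathcal G\subset\mathcal F$. We claim that for each $B\in\mathcal G$ there is a connected finite union of circles $\Gamma_B\subset5B$ such that:

1. $\Gamma_B$ encloses $2B$;
2. $\Gamma_B$ encloses every disc of $\mathcal G$ of radius at most $s_B$ that it meets;
3. $\int_{\Gamma_B}\rho\,ds\le6\|\rho\|_{L^2(5B)}$.

We use induction on the radius. For $3<t<4$, let $N_t$ consist of those $B'\in N(B)\cap\mathcal G$ for which $2B'$ meets $\partial(tB)$. Put
$$\Gamma^t=\partial(tB)\cup\bigcup_{B'\in N_t}\Gamma_{B'}.$$
For $B'\in N_t$ we have $5B'\subset5B$. The circle $\partial(tB)$ meets $2B'$ and leaves $5B'$, so it meets $\Gamma_{B'}$. Thus $\Gamma^t$ is connected, lies in $5B$, and has property 1.

For property 2, suppose that $\Gamma^t$ meets $B''\in N(B)\cap\mathcal G$. If $B''\in N_t$, it is enclosed. Otherwise $B''$ meets some $\Gamma_{B'}$ with $B'\in N_t$. If $s_{B''}>s_{B'}$, then $\partial(tB)$ passes within $7s_{B'}\le0.07s_{B''}$ of $B''$, which forces $B''\in N_t$. So $s_{B''}\le s_{B'}$, and $B''$ is enclosed by induction.

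A given $B'$ belongs to $N_t$ for a set of $t$ of measure at most $4s_{B'}/s_B$. By Cauchy–Schwarz and by (2) applied to $\rho\mathbf 1_{5B}$,
$$\int_3^4\!\int_{\Gamma^t}\rho\,ds\,dt\le\big(\sqrt{7\pi}+24C_1\sqrt{\varepsilon_0}\big)\|\rho\|_{L^2(5B)}\le6\|\rho\|_{L^2(5B)}.$$
A suitable choice of $t$ proves the claim.

Now let $B$ be a top disc and $\tau>0$. By the Vitali–Carathéodory theorem, choose a lower semicontinuous $\rho\in L^2$ with
$$\rho\ge|h'|\mathbf 1_{\mathbb C\setminus E}+\tau\rho_Y+\tau\ \text{ on }\overline{5B},\qquad\|\rho\|_{L^2(5B)}\le\|h'\|_{L^2(5B\setminus E)}+O(\tau).$$
Exhaust $\mathcal F$ by finite families $\mathcal G_k\ni B$ and apply the claim to each.

The boundary of the unbounded component of $\mathbb C\setminus\Gamma_B$ is a connected finite graph. It misses all discs of $\mathcal G_k$, by property 2 and because $B$ is a top disc. Since $u$ is an open map, its extrema on the enclosed set are attained on this graph. So the graph contains an arc $\gamma_k$ at whose endpoints $u$ differs by at least $\operatorname{osc}_{2B}u$.

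Since $\rho\ge\tau$, these arcs have bounded length. A subsequence converges to a rectifiable path $\gamma$ that misses every disc of $\mathcal F$. By lower semicontinuity, $\int_\gamma\rho\,ds\le6\|\rho\|_{L^2(5B)}$. Now $\gamma\cap E\subset Y$ and $\int_\gamma\rho_Y\,ds<\infty$. Apply Lemma 2 and (1), and let $\tau\to0$. ∎

*Proof of Proposition 1.* By Lemma 2, almost every horizontal line $\ell$ satisfies
$$|u(\ell\cap E)|\le\sum_{B\text{ top},\ 2B\cap\ell\ne\emptyset}\operatorname{osc}_{2B}u.$$
By Lemma 3 and (2), the integral of the right side over all horizontal lines is at most
$$24C_1\Big(\sum_{B\in\mathcal F}s_B^2\Big)^{1/2}\big(\operatorname{area}h(\{0<\operatorname{dist}(\cdot,E)<5\eta\})\big)^{1/2}.$$
As $\eta\to0$, the sum stays bounded because the sets $F_B$ are disjoint, and the area tends to $0$. Thus $|u(\ell\cap E)|=0$ for almost every horizontal line. The same holds for vertical lines.

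By (1), $u$ is absolutely continuous on almost every such line, with partial derivatives bounded almost everywhere by $|h'|\mathbf 1_{\mathbb C\setminus E}\in L^2_{\rm loc}$. So $h\in W^{1,2}_{\rm loc}$ and $\bar\partial h=0$ almost everywhere. By Weyl's lemma, $h$ is conformal. ∎

John-accessible sets arise in dynamics as follows.

**Lemma 4.** *Let $c\in M$. A compact forward invariant set $Y\subset J_c$ that is disjoint from the closure of the critical orbit is John-accessible in $J_c$.*

*Proof.* Write $f=f_c$. Choose $\delta$ so that the discs $B(y,2\delta)$, $y\in Y$, miss the critical orbit. Let $\phi_{y,m}$ be the branch of $f^{-m}$ on $B(f^my,2\delta)$ that sends $f^my$ to $y$.

We have $\phi_{y,m}'(f^my)\to0$ uniformly in $y$. Otherwise, by Koebe's theorem, discs of a fixed radius centred on $J_c$ would have uniformly bounded images under arbitrarily high iterates, which is impossible. Fix $m$ so that $|\phi'_{y,m}|\le1/4$ on $B(f^my,\delta)$ for all $y$.

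Choose $t>0$ so small that every point of $J_c$ is within $\delta/4$ of $\{G_c=t\}$, and every external ray segment between potentials $2^{-m}t$ and $t$ has diameter less than $\delta/4$. The latter is possible because these segments have bounded hyperbolic length and approach $J_c$ as $t\to0$.

Start with a point of potential $t$ in $B(f^{Nm}y,\delta/2)$. Pull it back $m$ steps along the orbit of $y$, and extend it along its ray up to potential $t$. The resulting segment lies in $B(f^{(N-1)m}y,\delta/2)$, so we can repeat the operation until we reach $y$.

Let $N\to\infty$ and take a limit of the angles. We obtain a ray whose part below potential $t$ is $\bigcup_k\phi_{y,km}(\tau_k)$, where
$$\tau_k\subset\overline{B(f^{km}y,\delta/2)}\cap\{2^{-m}t\le G_c\le t\}.$$
The segments $\tau_k$ stay a definite distance from $J_c$. By Koebe's theorem the ray lands at $y$ and satisfies the John inequality with a uniform constant. ∎

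## 3. Two estimates for the puzzle

Fix $\mathcal K$, and put $A_k=P_k\setminus\overline{P_{k+1}}$. Near a regular parameter, the puzzle up to depth $b+1$ moves continuously. By compactness we can choose a bounded function $b=b(c)$ and a constant $\kappa>0$ such that the following holds for all $c\in\mathcal K$.

**(U)** We have $B(0,\kappa)\subset P_{b+1}$. The set $A_b$ is an annulus of modulus at least $\kappa$. It contains the $\kappa$-neighbourhood of an essential Jordan polygon $\gamma_c$ of length at most $1/\kappa$. For some $w_c\in\gamma_c$ we have $G_c>2^{-b-1}$ on $B(w_c,\kappa)$.

In this section $c\in\mathcal K$ is renormalizable of period $p$, and $f=f_c$. Recall that any two pieces are nested or disjoint. A piece is *critical* if it contains $0$.

Let $k_*$ be the least $k>b$ such that $f^j(0)\notin P_k$ for $0<j<p$. Then:

**(D)** A noncritical piece containing one of $f(0),\dots,f^{p-1}(0)$ is disjoint from $P_{k_*}$.

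This applies to the pieces $f^j(P_{k_*+p})$ with $0<j<p$. In particular, $f^p:P_{k_*+p}\to P_{k_*}$ has degree two.

The next lemma is a finite version of the Branner–Hubbard–Yoccoz count of children (see [Mi1]).

**Lemma 5.** *For $b<L\le k_*$ there is a set of depths $S_L\subset[L,L+p-1]$ such that, for $l\in S_L$, the map $f^{l-b}:A_l\to A_b$ is an unbranched covering of some degree $d_l$, and*
$$\sum_{l\in S_L}1/d_l\ge1/4.$$
*If $l\in S_{k_*}$, then $f^i(A_l)\cap P_{k_*}=\emptyset$ for $0<i\le l-b$.*

*Proof.* Call $l=k+j$, where $j\ge1$, a *child* of $k$ if $f^j(0)\in P_{k+1}$ and the pieces $f^i(P_l)$, $0<i<j$, are noncritical. Then $f^j:A_l\to A_k$ is a double covering. We have $j\le p$, and each depth has at most one parent. Every $k$ has a *first child*, obtained by taking for $j$ the first return time of $0$ to $P_{k+1}$.

Call $k$ *excellent* if the critical orbit misses $P_k\setminus P_{k+1}$. Children of an excellent depth are excellent.

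We will find further children by the following observation. Suppose the critical orbit first enters a set $S\not\ni0$ at the point $y=f^t(0)$. Suppose also that $y$ lies in a piece $W\subset S$ that $f^s$ maps univalently onto $P_k$, with $f^s(y)\in P_{k+1}$. Then $k+t+s$ is a child of $k$. Indeed, if $f^i(P_{k+t+s})$ were critical for some $0<i<t$, then $f^{t-i}(0)\in W$, contrary to the choice of $t$.

Let $l=k+j$ be the first child of $k$.

*(a) If $l$ is not excellent, then $k$ has a second child.*

Take $S=P_l\setminus P_{l+1}$ and $y$ as above. Then $f^j(y)\in P_k\setminus P_{k+1}$. Let $s>j$ be minimal with $f^s(y)\in P_{k+1}$. The piece $W\ni y$ of depth $k+s$ lies in $S$. For $0<i<j$, the piece $f^i(W)$ lies in $f^i(P_l)$. For $j\le i<s$, it has depth at least $k+1$ and contains a point outside $P_{k+1}$. All these pieces are noncritical, so the observation applies.

*(b) If $k$ is excellent and $b\le k\le k_*-2$, then $k$ has a second child.*

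Here $j<p$. The critical orbit meets $S=P_{k+1}\setminus P_{l+1}$. Otherwise the orbit of $0$ would never leave the domain of the degree two map $f^j:P_{l+1}\to P_{k+1}$. This would give $f^j(0)\in P_{k+1+mj}$ for all $m$, contradicting the minimality of $p$.

Let $y$ be the first entry point to $S$, let $s\ge1$ be its first return time to $P_{k+1}$, and let $W\ni y$ have depth $k+s$. The pieces $f^i(W)$, $0<i<s$, are noncritical. If $W$ were critical, then $f^s(0)\in P_k$, hence $f^s(0)\in P_{k+1}$ and $s\ge j$. Then $y\in P_l\setminus P_{l+1}$, although $l$ is excellent. So $W$ is noncritical. It follows that $W\subset S$, and the observation applies.

Now descend from $b$, choosing each child uniformly at random, and stop at the first depth that is at least $L$. Let $S_L$ be the set of possible outcomes. Along a line of descent, an only child occurs at most twice. The first only child is excellent by (a). After that, by (b), only the parent $k_*-1$ can have a single child.

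An outcome $l$ of generation $m$ has $d_l=2^m$, and therefore has probability at most $4/d_l$. Summing the probabilities gives the inequality.

For the last assertion, $f^i(A_l)$ lies either in some $A_k$ with $k<k_*$ or in a piece to which (D) applies. ∎

**Lemma 6.** *If $\iota(c)\ge\Lambda$, then $P_{k_*+p}\supset B(0,R_1\operatorname{diam}K'_c)$, where $R_1=R_1(\mathcal K,\Lambda)\to\infty$ as $\Lambda\to\infty$.*

*Proof.* Put $r=\operatorname{diam}K'_c\le2/\Lambda$. Call a piece *large* if it contains $B(0,Tr)$, where $T$ tends to infinity with $\Lambda$, uniformly on $\mathcal K$.

We first show that if $P_k$ is large, then so is $P_{k+p}$. We may assume $1<T\le\Lambda$. Then $B=B(0,Tr)$ contains none of $f(0),\dots,f^{p-1}(0)$. So the component $W\ni0$ of $f^{-p}(B)$ maps to $B$ with degree two, and
$$\operatorname{mod}(W\setminus K'_c)=\tfrac12\operatorname{mod}(B\setminus K'_c).$$
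By Teichmüller's modulus estimate, $\operatorname{dist}(0,\partial W)/r\to\infty$. Finally, $W\subset P_{k+p}$.

If $k_*\le b+p+1$, then $P_{b+1}$ is large by (U). Hence so is $P_{b+1+2p}\subset P_{k_*+p}$.

Otherwise let $L=k_*-1-p>b$. The annuli $A_l$, $l\in S_L$, separate $P_{k_*-1}$ from $\partial P_L$ and have total modulus at least $\kappa/4$. By the definition of $k_*$, we have $\operatorname{diam}P_{k_*-1}\ge\Lambda r$. The Grötzsch and Teichmüller estimates show that $P_L$ is large. Hence so is $P_{L+3p}\subset P_{k_*+p}$. ∎

## 4. Proof of Theorem A

Let $f=f_c$ satisfy the hypothesis, with $\Lambda$ large. Since $f$ is infinitely renormalizable, $K_c=J_c$ has empty interior [Mc1, Theorem 8.1]. Constants $C$ may depend on $\mathcal K$, but not on $\Lambda$, on $n$, or on the number $\varepsilon$ introduced below.

### 4.1. The renormalizations

We construct degree two proper maps $g_n=f^{q_n}:U_n\to V_n$, with filled Julia sets $K_n$ of diameter $r_n$, and $2$-quasiconformal homeomorphisms $h_n$ of $\mathbb C$ fixing $0$. They will have the following properties.

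- **(T1)** $h_n$ is a hybrid conjugacy from $f_{c_n}$ on $\{G_{c_n}<1\}$ to $g_n$ on $D_n:=h_n(\{G_{c_n}<1\})\subset U_n$.
- **(T2)** $f^i(U_n)\cap V_n=\emptyset$ for $0<i<q_n$.
- **(T3)** $U_n\supset B(0,Rr_n)$, where $R=R(\mathcal K,\Lambda)\to\infty$ as $\Lambda\to\infty$.

Since $2$-quasiconformal maps of $\mathbb C$ are uniformly quasisymmetric, $D_n\subset B(0,C_0r_n)$ for an absolute constant $C_0$. Also $g_n^{-1}(D_n)\subset D_n$.

Start with $q_0=1$, $U_0=V_0=\mathbb C$ and $h_0=\mathrm{id}$. Given level $n$, use the puzzle of $c_n$ to define
$$V_{n+1}=h_n(P_{k_*}),\qquad U_{n+1}=h_n(P_{k_*+p}),\qquad q_{n+1}=pq_n.$$
Property (T2) follows from (D) and from (T2) at level $n$. Property (T3) follows from Lemma 6 and quasisymmetry.

To construct $h_{n+1}$, write $g=g_{n+1}=g(0)+\chi^2$ with $\chi$ univalent on $U_{n+1}$. Conjugate by a linear map so that $\chi'(0)=1$. By Koebe's theorem and $g(K_{n+1})=K_{n+1}$, the rescaled set $K_{n+1}$ has diameter comparable to $1$.

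Fix a large absolute constant $T$. For large $R$, the map $g$ is $C^1$-close to $z^2+g(0)$ on $B(0,2T)$. Interpolating between the two on $T\le|z|\le2T$ gives a $2$-quasiregular map of $\mathbb C$ whose orbits visit that annulus at most once. The measurable Riemann mapping theorem gives a $2$-quasiconformal hybrid conjugacy with a quadratic polynomial. By uniqueness of straightening, this polynomial is $f_{c_{n+1}}$. Since $T$ is large compared with $C_0$, (T1) holds.

Note that $Rr_{n+1}\le C_0r_n$, so $r_n\to0$.

### 4.2. Inverse branches

For $n\ge1$, let $\mathcal B_n$ be the set of holomorphic maps $\psi:V_n\to\mathbb C$ such that $f^k\circ\psi=\mathrm{id}$ for some $k=k(\psi)\ge0$. Let
$$E_n=\{z\in V_n:\ f^t(z)\notin V_n\text{ for all }t\ge1\}.$$

**Lemma 7.**

*(a) If $\psi_1\ne\psi_2$ and $k(\psi_2)\ge k(\psi_1)$, then $\psi_2(V_n)\cap\psi_1(K_n)=\emptyset$.*

*(b) The sets $\psi(E_n)$, $\psi\in\mathcal B_n$, are pairwise disjoint.*

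*(c) If $f^t(z)\in D_n$, then $z\in\psi(D_n)$ for some $\psi\in\mathcal B_n$. One can take $\psi\neq\mathrm{id}$ unless $t=mq_n$ and $z,g_n(z),\dots,g_n^m(z)$ all lie in $D_n$.*

*Proof.* By (T2), if a component $W$ of $f^{-t}(V_n)$ with $t>0$ meets $K_n$, then
$$t=mq_n\quad\text{and}\quad0\in W=g_n^{-m}(V_n).\tag{3}$$

(a) If the times are equal, the images of $V_n$ are distinct components of the same preimage. Otherwise, an intersection would make $f^{k(\psi_1)}(\psi_2(V_n))$ a univalent pullback of $V_n$ that meets $K_n$. This contradicts (3).

(b) For $z\in\psi(E_n)$, the number $k(\psi)$ is the time of the last visit of $z$ to $V_n$. So $z$ determines $\psi$.

(c) Take the least $s\ge0$ with $s\equiv t\pmod{q_n}$ such that $f^s(z),f^{s+q_n}(z),\dots,f^t(z)$ all lie in $D_n$. Pull $V_n$ back along $z,\dots,f^s(z)$. If a pullback before time $s$ contained $0$, then (3) would give $f^{s-q_n}(z)\in g_n^{-1}(D_n)\subset D_n$, contradicting minimality. So the pullback is univalent. It is the identity only if $s=0$. ∎

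### 4.3. The main estimate

The next proposition says that the set of points that never return to $V_n$ is much larger than $D_n$, in a conformally invariant sense. Comparing escape with return is familiar from the area problem (see [AL]).

**Proposition 8.** *For every sufficiently small $\varepsilon>0$ there is $\Lambda$ such that, for all $n\ge1$ and all univalent maps $\psi:V_n\to\mathbb C$,*
$$r_n^2|\psi'(0)|^2\le\varepsilon\operatorname{area}\psi(E_n).\tag{4}$$

We first record a consequence of (4) at a given level. For $\psi_1\in\mathcal B_n$, let $\Phi$ map $\widehat{\mathbb C}\setminus\psi_1(K_n)$ conformally onto $\mathbb D$, with $\Phi(\infty)=0$. Apply (4) to the maps $\Phi\circ\psi$ and use Lemma 7(b). This gives
$$\sum_{\psi\in\mathcal B_n:\ \psi(V_n)\cap\psi_1(K_n)=\emptyset}r_n^2|(\Phi\circ\psi)'(0)|^2\le\pi\varepsilon.\tag{5}$$

*Proof of Proposition 8.* Let $n\ge0$, and assume (4) at level $n$ if $n\ge1$. We prove (4) at level $n+1$. Puzzle notation refers to $c_n$. Put
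$$A=h_n(A_b),\qquad\gamma=h_n(\gamma_{c_n}),\qquad w=h_n(w_{c_n}),\qquad H=h_n(\{G_{c_n}>2^{-b-1}\}).$$
By (U) and quasisymmetry, there are $\delta>0$ and $N$, depending only on $\mathcal K$, such that:

- $A$ contains the $2\delta r_n$-neighbourhood of $\gamma$;
- $\gamma$ consists of $N$ consecutive arcs of diameter less than $\delta r_n$;
- $\Delta:=B(w,\delta r_n)\subset H$, and $\operatorname{dist}(H,K_n)\ge\delta r_n$.

*Step 1: half of $\Delta$ never enters $V_{n+1}$.*

Put $Z_0=\emptyset$, and put $Z_n=\bigcup_{\psi\in\mathcal B_n\setminus\{\mathrm{id}\}}\psi(D_n)$ for $n\ge1$. For $n\ge1$, take $\psi_1=\mathrm{id}$ in (5). Lemma 7(a) and Koebe's theorem give $\operatorname{area}\Phi(Z_n)\le C\varepsilon$.

The connected set $H$ joins $\Delta$ to $\infty$ and stays at distance at least $\delta r_n$ from $K_n$. The capacity of $K_n$ is at least $r_n/4$. So Koebe's theorem gives $|\Phi'|\ge1/(Cr_n)$ on $\Delta$. If $\varepsilon$ is small in terms of $\mathcal K$, it follows that $\Delta\setminus Z_n$ has at least half the area of $\Delta$.

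Suppose that $z\in\Delta\setminus Z_n$ and $f^t(z)\in V_{n+1}\subset D_n$. Then $f^t(z)=g_n^m(z)$, with all intermediate $g_n$-iterates in $D_n$. This is Lemma 7(c) for $n\ge1$, and is clear for $n=0$. Hence
$$G_{c_n}(h_n^{-1}z)\le G_{c_n}(h_n^{-1}f^tz)<2^{-k_*}\le2^{-b-1},$$
which contradicts $z\in H$.

*Step 2: pulling back.*

Let $l\in S_{k_*}$, and consider the covering $F=f^{q_n(l-b)}:h_n(A_l)\to A$ of degree $d_l$. By Lemma 5, (T2) and Step 1,
$$F^{-1}(\Delta\setminus Z_n)\subset E_{n+1}.$$

Let $\psi$ be univalent on $V_{n+1}$. Let $a_1,\dots,a_{d_l}$ be the absolute values of the derivatives at $w$ of the branches of $\psi\circ F^{-1}$. Each branch is univalent on any disc contained in $A$. By Koebe's theorem,
$$\operatorname{area}\psi(E_{n+1}\cap h_n(A_l))\ge C^{-1}r_n^2\sum_ia_i^2.$$

The Jordan curve $F^{-1}(\gamma)$ consists of $d_l$ lifts of $\gamma$. Applying Koebe's theorem along the $N$ arcs of each lift gives
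$$\big(\operatorname{diam}\psi(F^{-1}\gamma)\big)^2\le Cr_n^2\Big(\sum_ia_i\Big)^2\le Cd_l\,r_n^2\sum_ia_i^2.$$

Since $l+1\le k_*+p$, this curve surrounds $U_{n+1}$. By (T3) and the one-quarter theorem, its image has diameter at least $Rr_{n+1}|\psi'(0)|/4$. Thus
$$\operatorname{area}\psi(E_{n+1}\cap h_n(A_l))\ge\frac{R^2r_{n+1}^2|\psi'(0)|^2}{Cd_l}.$$
The annuli $A_l$ are disjoint and $\sum1/d_l\ge1/4$. So (4) holds at level $n+1$ once $R^2\ge4C/\varepsilon$. This condition does not depend on $n$. ∎

### 4.4. Applying the criterion

Fix $n\ge1$. For $\psi\in\mathcal B_n$, let $B_\psi$ be the disc with centre $\psi(0)\in J_c$ and radius $s_\psi=8C_0r_n|\psi'(0)|$. For large $R$, Koebe's theorem gives
$$\psi(D_n)\subset\tfrac14B_\psi,\qquad100B_\psi\subset\psi(V_n),\qquad\operatorname{diam}\psi(K_n)\ge s_\psi/(32C_0).\tag{6}$$

It also gives $B_\psi\subset\psi(B(0,32C_0r_n))$. So $G_c$ is bounded on $B_\psi$ by its supremum on $B(0,32C_0r_n)$, which tends to $0$. Since $K_c$ has empty interior, $\sup_{\psi\in\mathcal B_n}s_\psi\to0$ as $n\to\infty$.

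Suppose that $\psi\ne\psi_1$, $s_\psi\le s_{\psi_1}$ and $10B_\psi\cap10B_{\psi_1}\neq\emptyset$. Then $\psi(0)\in\psi(K_n)\cap\psi_1(V_n)$. Lemma 7(a) first forces $k(\psi)>k(\psi_1)$, and then gives $\psi(V_n)\cap\psi_1(K_n)=\emptyset$. Thus $\psi$ occurs in the sum (5), and
$$100s_\psi\le|\psi(0)-\psi_1(0)|<20s_{\psi_1}.$$
In particular, every $B_\psi$ is contained in a disc of the family that is maximal for inclusion. Let $\mathcal F_n$ consist of these maximal discs.

If both discs above belong to $\mathcal F_n$, then also $|\psi(0)-\psi_1(0)|\ge s_{\psi_1}/2$. By (6) and Koebe's theorem outside $\frac14B_{\psi_1}$, we get $|\Phi'(\psi(0))|\ge1/(Cs_{\psi_1})$. Now (5) says that $\mathcal F_n$ is $C\varepsilon$-sparse. Choose $\varepsilon$ small enough for Proposition 8 and with $C\varepsilon\le\varepsilon_0$, and then choose $\Lambda$.

By Lemma 7(c), $J_c\setminus\bigcup\mathcal F_n$ is contained in the set of points of $J_c$ whose orbits never enter $D_n$. This set is compact and forward invariant. It misses $\bigcup_{i<q_n}f^i(K_n)$, which contains the closure of the critical orbit. By Lemma 4 it is John-accessible. Proposition 1 now proves Theorem A. ∎

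## 5. Proof of Theorem B

A compact set $E$ is *CNED* (countably negligible for extremal distances) if the following holds. For any two disjoint nondegenerate continua, the modulus of the family of paths joining them is unchanged when we keep only the paths that meet $E$ in countably many points.

We use two known results.

- **[N, Theorem 1.5], with [O, Theorem 5.1].** A compact plane set is removable if and only if it is CNED.
- **Schleicher–Zakeri [SZ], Zakeri [Z].** Suppose $f_c$ has an irrationally indifferent fixed point $\alpha$, and two external rays land at $z$. Then the orbit of $z$ hits $0$ in the Siegel case, and hits $\alpha$ in the Cremer case.

### 5.1. An obstruction to the CNED property

Let $K$ be a nondegenerate continuum with connected complement $\Omega$, and let $J=\partial K$. Fix a conformal map $\varphi_\Omega:\Omega\to\{|w|>1\}$. Fix conformal maps $\varphi_U:U\to\mathbb D$ for the components $U=U_1,U_2,\dots$ of $\operatorname{int}K$. The preimages of radial lines are the *external* and *internal rays*. A ray is specified by a component and a direction $\zeta\in\partial\mathbb D$.

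**Proposition 9.** *Let $\Sigma\subset J$ be countable, and let $\Theta\subset\partial\mathbb D$ be a countable union of compact sets of logarithmic capacity zero. Suppose that whenever two distinct rays land at a point outside $\Sigma$, one of them is external and has direction in $\Theta$. Then $J$ is not CNED.*

This is related to Ntalampekos's result on packings (see [N, Theorem 1.9]) and to the role of zero capacity in Bishop's flexible curves [Bi].

*Proof.* The nonconstant paths meeting a compact set of capacity zero form a family of modulus zero. So there is a Borel function $\rho_0\in L^2(\mathbb C)$ with infinite integral on every nonconstant rectifiable path that meets $\Theta$. Define
$$\rho=(1+\rho_0\circ\varphi_\Omega)|\varphi_\Omega'|\ \text{ on }\Omega,\qquad\rho=2^{-j}|\varphi_{U_j}'|\ \text{ on }U_j,\qquad\rho=0\ \text{ on }J.$$
Then $\rho\in L^2_{\rm loc}$.

Call a simple rectifiable arc *good* if its endpoints are off $J$, it meets $J$ in a countable set, it misses $\Sigma$, and it has finite $\rho$-length. Consider paths with distinct endpoints off $J$ that meet $J$ countably. Apart from a family of modulus zero, each of them contains a good arc with the same endpoints.

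Let $\gamma$ be a good arc, parametrized by length, and let $T=\gamma^{-1}(J)$. The set $T$ is compact and countable. Call a parameter interval $I$ *tame* if $\gamma(I\setminus T)$ lies in a single component $U$ of $\mathbb C\setminus J$, and $\varphi_U\circ\gamma$ extends to a continuous path $\sigma$ on $I$.

**Claim.** *The whole parameter interval is tame.*

On a tame interval, the countability of $T$ gives, as in (1),
$$|\sigma(t)-\sigma(s)|\le\int_{[s,t]\setminus T}|\varphi_U'(\gamma)|.$$
Thus $\sigma$ is absolutely continuous and has finite length, so it extends to the endpoints of the interval. If $U=\Omega$, then $\int_\sigma\rho_0\,ds<\infty$, and the extended path misses $\Theta$.

Suppose that an endpoint $t_0$ of a tame interval lies in $T$, and let $\zeta=\sigma(t_0)\in\partial\mathbb D$. We show that the ray of $U$ with direction $\zeta$ lands at $\gamma(t_0)$. This is a version of Lindelöf's theorem.

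Given $\eta>0$, restrict $\sigma$ to a subinterval ending at $t_0$ on which $|\gamma-\gamma(t_0)|<\eta$. Let $C_r=\{|w-\zeta|=r\}\cap\varphi_U(U)$. For all small $r$ outside a countable set, $C_r$ contains a point $\sigma(t)$ with $t\notin T$. By the length–area inequality, every sufficiently small interval $[r,2r]$ contains such a radius $r'$ for which $\varphi_U^{-1}(C_{r'})$ has length less than $\eta$. By Koebe's theorem, the radial segment between distances $r$ and $2r$ from $\zeta$ has an image under $\varphi_U^{-1}$ whose diameter tends to $0$ with $r$. So the ray eventually stays within $3\eta$ of $\gamma(t_0)$, as required.

Now let $T'\subset T$ be the closed set of parameters that have no tame neighbourhood. Tameness is a local property, because $T$ is nowhere dense. If $T'$ is nonempty, then, being countable and compact, it has an isolated point $t_0$.

The intervals on the two sides of $t_0$ are tame, and each gives a ray landing at $\gamma(t_0)\notin\Sigma$. Neither is an external ray with direction in $\Theta$. By hypothesis the two rays coincide. So the components and the limits on the two sides agree, and $t_0$ has a tame neighbourhood. This contradiction proves the claim.

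If $\operatorname{int}K\ne\emptyset$, no good arc joins a closed disc in $\operatorname{int}K$ to a closed disc in $\Omega$. The family of all paths joining these discs has positive modulus. So $J$ is not CNED.

Suppose instead that $\operatorname{int}K=\emptyset$. The map $\varphi_\Omega$ has no continuous extension to $\mathbb C$, since an extension would omit $0$ and have degree one on large circles. So there are points $z_k,z_k'\in\Omega$ tending to the same point of $J$, whose images tend to different points of $\partial\mathbb D$.

Let $F_k$ and $F_k'$ be the external ray segments from $z_k$ and $z_k'$ to $\{|\varphi_\Omega|=2\}$. Their diameters are bounded below and their mutual distance tends to $0$. So the modulus of the family of all paths joining them tends to infinity.

Their images under $\varphi_\Omega$, however, stay at distance at least some $a\in(0,1)$ from each other. By the claim, the density $a^{-1}|\varphi_\Omega'|\mathbf 1_{\{1<|\varphi_\Omega|<3\}}$ is admissible for the good arcs joining $F_k$ to $F_k'$. Hence the joining paths that meet $J$ countably have modulus at most $8\pi/a^2$. Again $J$ is not CNED. ∎

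### 5.2. Irrationally indifferent cycles

*A Cremer fixed point.* There are no bounded Fatou components. By [SZ], Proposition 9 applies with $\Theta=\emptyset$ and with $\Sigma$ the backward orbit of $\alpha$.

*A Siegel fixed point.* Let $\Delta$ be the Siegel disc, and let $\varphi_\Delta$ conjugate $f=f_c$ to a rotation. Every bounded Fatou component $U$ is mapped conformally onto $\Delta$ by some $f^k$. Put $\varphi_U=\varphi_\Delta\circ f^k$, with $k$ minimal. Then $f$ maps rays to rays.

Two internal rays of one component cannot land together. They would bound a Jordan domain contained in $\operatorname{int}K_c$. Then $\varphi_U^{-1}$ would have constant radial limits on an arc, contrary to the Riesz uniqueness theorem.

Internal rays of two given different components have at most one common landing point. Two such points would give a Jordan curve in $K_c$ whose interior is a connected subset of $\operatorname{int}K_c$ meeting both components.

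Let $\Sigma$ consist of these countably many common landing points, together with the backward orbit of $0$.

Let $X$ be the set of points whose orbits miss $0$ and at which both an internal ray of $\Delta$ and an external ray land. Then $f(X)\subset X$. Each $x\in X$ has a unique internal angle. By [Z] it also has a unique external angle $\theta(x)\in\mathbb R/\mathbb Z$. The two rays at $x$ form an arc from $\alpha$ to $\infty$, and these arcs are disjoint except at their ends. So internal and external angles induce the same cyclic order on $X$.

Since $f$ rotates internal angles, doubling is injective and preserves cyclic order on $\Theta_0=\theta(X)$. We now use the classical linear complexity of such sets (compare [BS]). For each $k$, the set
$$\{\theta\in\Theta_0:\ 2^k\theta\in[0,1/2)\bmod1\}$$
is a cyclic interval of $\Theta_0$. Going once around $\Theta_0$, each binary digit therefore changes at most twice. So the first $n$ digits take at most $2n$ values, and $\overline{\Theta_0}$ is covered by $2n$ closed intervals of length $2^{-n}$.

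By Cauchy–Schwarz, every probability measure $\mu$ on $\overline{\Theta_0}$ satisfies
$$(\mu\times\mu)\{(\theta,\theta'):\ |\theta-\theta'|\le2^{-n}\}\ge\frac1{2n}.$$
The sum over $n$ diverges, so $\mu$ has infinite logarithmic energy. Thus $\overline{\Theta_0}$ has capacity zero.

Let $\Theta$ be the union of $\overline{\Theta_0}$ and its iterated preimages under doubling. Suppose that two distinct rays land at $x\notin\Sigma$. Then one is internal and the other is external. Some iterate of $x$ lies in $X$, so the external angle lies in $\Theta$. Proposition 9 applies.

In both cases $J_c$ is not CNED, and hence is not removable.

*Higher periods.* Suppose the cycle has period $m>1$. Then $c$ is a non-root boundary point of a hyperbolic component of period $m$. So $f_c^m$ has a quadratic-like restriction that is hybrid equivalent to a polynomial $f_{c'}$ with an irrationally indifferent fixed point [DH, Mi2]. Thus $J_c$ contains the image of $J_{c'}$ under a quasiconformal homeomorphism of $\mathbb C$. Removability is quasiconformally invariant and passes to compact subsets. So $J_c$ is not removable.

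### 5.3. The classification

Suppose that $f_c$ is not infinitely renormalizable and has no irrationally indifferent cycle. There are three cases.

- If $c\notin M$, then $J_c$ is a hyperbolic Cantor set, and is removable by [K, Proposition 3.5.1].
- If there is an attracting or parabolic cycle, then $f_c$ is geometrically finite with connected Julia set. So $J_c$ is removable by [LMMN, Theorem 9.2].
- Otherwise $c\in M$ and all cycles are repelling, and $J_c$ is removable by Kahn's theorem [K].

Together with §5.2, this proves Theorem B. ∎
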